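\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{The Oracle Complexity of Smooth Robust Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For smooth robust optimization (RO) with convex-concave constraints, the best power of the accuracy $\eps$ is known, but the best dependence on the problem data is not. Let $a$, $b$ and $k$ measure, relative to $\eps$, the curvature in the decision, the curvature in the uncertainty and the coupling between the two. We prove that every first-order algorithm, randomized or not, needs $\Omega(T)$ rounds of oracle calls, where $T=1+\sqrt a+\sqrt b+k+\sqrt k\,(ab)^{1/4}$. The last term is new. We also give an algorithm that does not need Slater's condition. If $b\le\max\{a,k\}$, it uses $\Oh(T)$ rounds for any number of constraints, up to a factor that is doubly logarithmic in the size of the Lagrange multipliers. Otherwise, for a fixed number of constraints, it loses at most one further logarithm. For convex-concave saddle-point problems we obtain the exact order $\Theta(T)$ in all regimes. This closes the gap between the lower bound of Zhang, Hong and Zhang and the upper bound of Wang and Li, in favor of the upper bound.
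\end{abstract}

\section{Introduction}

Robust optimization (RO) protects a decision against every value that the uncertain parameters may take in prescribed sets \citep{bgn}. We consider the problem
\begin{equation}\label{ro}\tag{\sc Robust}
f^\star=\min_{x\in\X}\Big\{f_0(x)\ :\ f_m(x):=\max_{z_m\in\Z_m}g_m(x,z_m)\le0\quad\forall m\in[M]\Big\},
\end{equation}
where $f_0$ is convex and each $g_m$ is convex in $x$ and concave in $z_m$. A point $x\in\X$ is an \emph{$\eps$-approximate optimal solution} if $f_0(x)\le f^\star+\eps$ and $f_m(x)\le\eps$ for all $m\in[M]$. In one \emph{round}, an algorithm chooses a point of $\X\times\Z_1\times\cdots\times\Z_M$ and receives the values and (sub)gradients of $f_0,g_1,\dots,g_M$ there. Projections onto the sets are counted separately.

The cost of conic reformulations has prompted a line of iterative methods for RO. \citet{bhkm} brought online learning to the problem. \citet{hk} combined it with a bisection on the optimal value and obtained $\Oh(\eps^{-2}\log\frac1\eps)$ rounds for Lipschitz data. \citet{ps} removed the bisection under Slater's condition, using projections onto lifted sets. The max-min-max algorithm ProM$^3$ of \citet{tcy}, whose setting we adopt, projects only onto $\X$ and the $\Z_m$. Under Slater's condition, its oracle complexity is $\Oh(\eps^{-3})$ for Lipschitz data and $\Oh(\eps^{-2})$ for smooth data (their Theorems~4 and~5). The best bounds we know of are $\Oh(\eps^{-2})$ and $\Oh(\eps^{-1})$, due to \citet{yly} and extended to variational inequalities by \citet{tb}. These two exponents cannot be lowered \citep{nes,ox}.

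What remains is the dependence on the data. Let $R_x$ and $R_z$ be the radii of the sets, and let $L_x$, $L_z$ and $L_{xz}$ bound the curvature in $x$, the curvature in $z_m$ and the mixed derivative (see Section~\ref{sec:conv}). Put
\begin{equation}\label{eq:T}
a=\frac{L_xR_x^2}{\eps},\quad b=\frac{L_zR_z^2}{\eps},\quad k=\frac{L_{xz}R_xR_z}{\eps},\qquad
T=1+\sqrt a+\sqrt b+k+\sqrt k\,(ab)^{1/4}.
\end{equation}
The $\Oh(\eps^{-1})$ bounds above grow at least linearly in $a$ and $b$. They also require Lagrange multipliers to exist, and depend on their size and on the Lipschitz constants of the constraints.

To our knowledge, the correct dependence on $(a,b,k)$ has been open even for a single saddle-point problem $\min_x\max_zg(x,z)$. The lower bound of \citet{zhz}, stated for strongly convex-strongly concave functions, corresponds here to $\sqrt a+\sqrt b+k$. Up to logarithms, this is attained when the coupling is bilinear \citep{jst}. For a general coupling, \citet{wl} improved on \citet{ljj} and obtained a bound that, after their rescaling and regularization, equals $T$ up to logarithms. They pointed out the gap, and nearly closed it for quadratic functions by improving the algorithm. We show that no such improvement is possible in general. We make three contributions.

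\begin{itemize}
\item We prove that every first-order algorithm for \ref{ro} needs $\Omega(T)$ rounds. This holds for randomized algorithms, a single constraint and bounded multipliers (Theorem~\ref{thm:lower}). When $a=b=k^2$, the bound is of order $k^{3/2}$, whereas the earlier lower bounds are of order $k$.

\item We solve \ref{ro} without Slater's condition in
\[
\Oh\Big(\Gamma\cdot\min\Big\{T+\sqrt{kb},\ MT\log\Big(2+\frac B\eps\Big)\Big\}\Big)
\]
rounds (Theorem~\ref{thm:upper}). Here $B$ bounds the function values. The factor $\Gamma$ is doubly logarithmic in the norm of a multiplier, and at most doubly logarithmic in $B/\eps$ if there is none. If $b\le\max\{a,k\}$, the bound is $\Oh(\Gamma T)$ and does not involve $M$. For Lipschitz data we obtain $\Oh(\Gamma\eps^{-2})$ (Theorem~\ref{thm:nonsmooth}).

\item We show that the complexity of smooth convex-concave saddle-point problems is $\Theta(T)$ for all values of the parameters, with no logarithmic factor on either side (Corollary~\ref{cor:sp}).
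\end{itemize}

A few remarks on earlier ideas are in order. The nesting of accelerated proximal loops around a weakly coupled problem is due to \citet{ljj} and \citet{wl}. \citet{kg} removed the logarithms from such a scheme when all smoothness constants are equal. Our loops use the form of Nesterov's acceleration given by \citet{at}, return both an average and a proximal center as in the sliding method of \citet{lan}, and end in an extragradient step \citep{nem}. \citet{zl} separated gradient calls from cheaper operations for constraints without uncertainty, and \citet{ch} used a doubly logarithmic search to tune step sizes. Chains and random rotations are standard in lower bounds \citep{nes,ws,cdhs}. The main new ingredient is the nonlinear link function of Section~\ref{sec:lower}. The paper is theoretical, and we have not optimized numerical constants.

\section{A Nested Three-Point Algorithm}\label{sec:alg}

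All norms are Euclidean unless indicated, and $\Oh(\cdot)$ hides only universal constants. Most of our effort goes into minimizing over $\X$ a function of the form
\[
\Phi(x)=\max_{0\le m\le M}\ \max_{z\in\Z_m}G_m(x,z).
\]
We call $G=(G_m)$ a \emph{family with constants $(L_x,L_{xz},L_z,D)$} if each $G_m$ is convex-concave, $\nabla_xG_m$ is $L_x$-Lipschitz in $x$, $\nabla_zG_m$ is $L_z$-Lipschitz in $z$, and
\begin{align}
|G_m(x,z)-G_m(x,z')-G_m(x',z)+G_m(x',z')|&\le L_{xz}\|x-x'\|\,\|z-z'\|,\label{eq:rect}\\
\|\nabla_xG_m(x,z)-\nabla_xG_l(x,z')\|&\le D\qquad\text{for }m\ne l.\notag
\end{align}
A single function is a family with $M=0$ and $D=0$.

A \emph{scenario} is a pair $w=(m,z)$ with $z\in\Z_m$, and we write $G(x,w)=G_m(x,z)$. A \emph{state} $c$ consists of points $z_m\in\Z_m$, one for each $m$, and a probability vector $\lambda$ with positive entries. Given positive weights $(\sigma,\rho,\tau)$, we set
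\[
P_c(m,z)=\rho\|z-z_m\|^2-\tau\log\lambda_m\ \ge0 .
\]
For two states, $P_c-P_{c'}$ is affine in $z$ for each $m$. Adding it to a family therefore leaves the constants unchanged. Every loop below returns an object of the following kind.

\begin{definition}[Step]\label{def:step}
Let $\gamma\ge0$. A \emph{$\gamma$-step} for $G$ from $(y,c)$, where $y\in\X$, is a tuple $(\bar x,y^+,c^+,\pi)$. It consists of points $\bar x,y^+\in\X$, a state $c^+$ and a finitely supported distribution $\pi$ on scenarios such that, for all $x\in\X$ and all scenarios $w$,
\begin{equation}\label{eq:step}
G(\bar x,w)-\E_\pi G(x,\cdot)\le\sigma\|x-y\|^2-\sigma\|x-y^+\|^2+P_c(w)-P_{c^+}(w)-\gamma\sigma\|\bar x-y\|^2 .
\end{equation}
\end{definition}

Since $\E_\pi G(x,\cdot)\le\Phi(x)$, a single step with small weights nearly minimizes $\Phi$. We assemble such a step from steps for easier families. The inequality has no error term, so the subproblems never have to be solved to high accuracy.

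\subsection{Outer Algorithm}\label{sec:outer}

We use two loops. The \emph{averaging loop} of length $n$ computes $n$ steps for $G/n$, each starting from the pair $(y^+,c^+)$ returned by the previous one. It returns the last such pair, together with the averages of the points $\bar x$ and of the distributions $\pi$. The \emph{acceleration loop} is Algorithm~\ref{alg:acc}.

\begin{algorithm}[ht]
\caption{Acceleration Loop.}\label{alg:acc}
\KwIn{a family $G$, a start $(y,c)$, weights $(\sigma,\rho,\tau)$ and a length $n\ge1$.}
Put $\omega_t=\frac{t(t+1)}{n(n+1)}$, $\theta_t=\frac2{t+1}$, $\sigma_t=\frac{1+\omega_t}2\sigma$, $\bar x_0=y_0=y$ and $c_0=c$.

\For{$t=1,\dots,n$}{
Set $\hat y_t=\frac{\sigma_{t-1}}{\sigma_t}y_{t-1}+\big(1-\frac{\sigma_{t-1}}{\sigma_t}\big)y$ and
\[G^t(x,w)=\omega_tG\big((1-\theta_t)\bar x_{t-1}+\theta_tx,\,w\big)-P_c(w)+P_{c_{t-1}}(w).\]
Compute a step $(u_t,y_t,c_t,\pi_t)$ for $G^t$ from $(\hat y_t,c_{t-1})$ with weights $(\sigma_t,\rho,\tau)$.

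Set $\bar x_t=(1-\theta_t)\bar x_{t-1}+\theta_tu_t$.}
\KwOut{$(\bar x_n,\ y_n,\ c_n,\ \sum_t\omega_t\theta_t\pi_t)$.}
\end{algorithm}

The \emph{outer algorithm} is an acceleration loop of length $n_1$. Its steps are computed by averaging loops of length $n_2$, whose steps are computed by the inner algorithm of Section~\ref{sec:inner}. The parameters are
\begin{equation}\label{eq:par}
\begin{gathered}
\sigma=\frac\eps{3R_x^2},\qquad\rho=\frac\eps{3R_z^2},\qquad\tau=\frac\eps{3\log(M+2)},\\
K=\lceil204k\rceil,\qquad n_2=\big\lceil K\min\{1,\sqrt{b/a}\}\big\rceil,\qquad n_1=\lceil K/n_2\rceil .
\end{gathered}
\end{equation}

To solve \ref{ro}, let $v(x)=\max_m[f_m(x)]_+$ and $\eta=\eps/8$. For $s\in(0,1]$, take $G_0=sf_0$, with $\Z_0$ a single point, and $G_m=sf_0+g_m$. Then $\Phi=sf_0+v$. We compute an $\eta$-minimizer $x_s$ of this function and an estimate $\hat v_s\in[v(x_s)-\eta,v(x_s)]$, and call $s$ \emph{good} if $\hat v_s\le3\eta$.

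The \emph{penalty search} returns $x_1$ if $s=1$ is good. Otherwise it tries $s=2^{-j}$ for $j=1,2,4,8,\dots$ until one is good. It then bisects on the integer $j$ to find a good $s$ for which $2s$ is not good, and returns
\begin{equation}\label{eq:mix}
\hat x=(1-\theta)x_s+\theta x_{2s},\qquad\theta=3\eta/\hat v_{2s}.
\end{equation}
The bisection keeps one endpoint of each kind, so it needs no monotonicity.

\subsection{Inner Algorithm}\label{sec:inner}

A family is \emph{nominal} if every $\Z_m$ is a single point. In that case $\pi$ is a probability vector and $P_c(m)-P_{c^+}(m)=\tau\log(\lambda_m^+/\lambda_m)$. We compute steps for nominal families in four layers.
\begin{enumerate}
\item[(N1)] If the $G_m$ are affine and $D^2\le\sigma\tau$, set
\[
\pi_m\propto\lambda_me^{G_m(y)/\tau},\qquad\bar x=y^+=\Proj_\X\Big(y-\frac1{2\sigma}\sum_m\pi_m\nabla G_m\Big),\qquad\lambda_m^+\propto\lambda_me^{G_m(\bar x)/\tau}.
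\]
\item[(N2)] If the $G_m$ are affine, run Algorithm~\ref{alg:acc} with $n=1+\lceil3D/\sqrt{\sigma\tau}\rceil$, using (N1).
\item[(N3)] If $L_x\le\sigma/4$, apply (N2) to the linearizations of the $G_m$ at $y$.
\item[(N4)] In general, run Algorithm~\ref{alg:acc} with $n=1+\lceil6\sqrt{L_x/\sigma}\rceil$, using (N3).
\end{enumerate}
Only the linearization in (N3) calls the first-order oracle. An \emph{ascent step} at $x$ from $z_m$ with weight $\rho$ is (N4) applied to the single function $-G_m(x,\cdot)$ on $\Z_m$, with $\rho$ in the role of $\sigma$. The ascent steps for different $m$ share their rounds. Algorithm~\ref{alg:inner} combines these routines when the coupling is weak.

\begin{algorithm}[ht]
\caption{Inner Algorithm.}\label{alg:inner}
\KwIn{a family $G$, a start $(y,c)$ with $c=((z_m),\lambda)$, and weights $(\sigma,\rho,\tau)$.}
(Prediction) For each $m$, take an ascent step at $y$ from $z_m$ with weight $\rho/20$. Let $\tilde z_m$ be the first entry of its output.

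($x$-update) Apply (N4) to the nominal family $(G_m(\cdot,\tilde z_m))_m$ from $(y,\lambda)$, obtaining $(\bar x,y^+,\lambda^+,\pi)$.

(Correction) For each $m$, take an ascent step at $\bar x$ from $z_m$ with weight $\rho$. Let $\hat z_m$ and $z_m^+$ be the first two entries of its output.

\KwOut{$\bar x$, $y^+$, $c^+=((z_m^+),\lambda^+)$ and the distribution with mass $\pi_m$ at $(m,\tilde z_m)$.}
\end{algorithm}

\section{Convergence Analysis}\label{sec:conv}

Our assumptions are essentially those of \citet{tcy}, with Slater's condition removed and with common constants for all constraints.

\begin{assumption}\label{ass:basic}
The sets $\X,\Z_1,\dots,\Z_M$ are compact and convex. We know points $x^0\in\X$ and $z_m^0\in\Z_m$ such that $\|x-x^0\|\le R_x$ on $\X$ and $\|z-z_m^0\|\le R_z$ on $\Z_m$. The function $f_0$ is convex, each $g_m$ is convex-concave, and all are continuous and bounded by $B$ in absolute value on these sets. The \ref{ro} problem is feasible.
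\end{assumption}

\begin{assumption}[Smoothness]\label{ass:smooth}
The functions are continuously differentiable, and $\|\nabla_xg_m\|\le D$. There are constants $L_x,L_{xz},L_z>0$ such that $\nabla f_0$ and all $\nabla_xg_m(\cdot,z)$ are $L_x$-Lipschitz, and
\[
\|\nabla_zg_m(x,z)-\nabla_zg_m(x',z')\|\le L_{xz}\|x-x'\|+L_z\|z-z'\|.
\]
\end{assumption}

Integrating the last inequality along a segment in $z$ gives \eqref{eq:rect}. Hence the family in the penalty search has constants $(2L_x,L_{xz},L_z,2D)$.

A \emph{multiplier} is a vector $\lambda^\star\ge0$ with $f_0+\sum_m\lambda_m^\star f_m\ge f^\star$ on $\X$. We set
\[
\Lambda=\min\{\|\lambda^\star\|_1,\ B/\eps\},\qquad\Gamma=\log\log(16+\Lambda),
\]
where $\|\lambda^\star\|_1=\infty$ if no multiplier exists. The algorithm does not need to know $\Lambda$. Under Slater's condition, $\Gamma$ is bounded independently of $\eps$.

\subsection{Outer Convergence Rate}

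The two loops trade length for smaller constants.

\begin{proposition}\label{prop:outer}
Let $G$ have constants $(L_x,L_{xz},L_z,D)$.
\begin{enumerate}
\item[(i)] In Algorithm~\ref{alg:acc}, $\sigma_t\ge\sigma/2$ and $G^t$ has constants $(4L_x/n^2,\,2L_{xz}/n,\,L_z,\,2D/n)$. If every computed step is a $\gamma$-step, then the output is a $\frac\gamma{1+2\gamma}$-step for $G$.
\item[(ii)] The averaging loop turns $n$ $0$-steps for $G/n$ into a $0$-step for $G$.
\end{enumerate}
\end{proposition}

\subsection{Inner Convergence Rate}

Under weak coupling, a step costs no more than treating the two variables separately.

\begin{proposition}\label{prop:inner}
Let $G$ have constants $(L_x,L_{xz},L_z,D)$.
\begin{enumerate}
\item[(i)] If $G$ is nominal, (N4) returns a $\frac1{10}$-step. It uses $\Oh(1+\sqrt{L_x/\sigma})$ rounds and $\Oh(1+\sqrt{L_x/\sigma}+D/\sqrt{\sigma\tau})$ projections onto $\X$.
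\item[(ii)] If $L_{xz}\le\sqrt{\sigma\rho}/24$, Algorithm~\ref{alg:inner} returns a $0$-step. In addition to the cost in (i), it uses $\Oh(1+\sqrt{L_z/\rho})$ rounds and projections onto each $\Z_m$.
\end{enumerate}
\end{proposition}

\subsection{Oracle Complexity}

We first state the cost of minimizing $\Phi$. The sets are as in Assumption~\ref{ass:basic}, and $a,b,k,T$ are defined by \eqref{eq:T}.

\begin{theorem}\label{thm:minmax}
Let $G$ be a family of $M+1$ functions with constants $(L_x,L_{xz},L_z,D)$.
\begin{enumerate}
\item[(i)] The outer algorithm finds an $\eps$-minimizer of $\Phi$ with $\Oh(T+\sqrt{kb})$ rounds and projections onto each $\Z_m$, and $\Oh(T+\sqrt{kb}+DR_x\sqrt{\log(M+2)}/\eps)$ projections onto $\X$.
\item[(ii)] For a single function $G$ on $\X\times\Z$, a pair $(\bar x,\bar z)$ with $\max_zG(\bar x,z)-\min_xG(x,\bar z)\le\eps$ can be found with $\Oh(T)$ rounds and projections.
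\item[(iii)] If $M\ge1$ and $|G_m|\le B$ for all $m$, an $\eps$-minimizer of $\Phi$ can be found with $\Oh(MT\log(2+B/\eps))$ rounds and projections onto each set.
\end{enumerate}
\end{theorem}

Part (iii) applies part (ii) inside a center-of-gravity search over $\lambda$. It is a bound on oracle calls only. Adding the penalty search gives our main upper bound.

\begin{theorem}\label{thm:upper}
Under Assumptions~\ref{ass:basic} and~\ref{ass:smooth}, a deterministic algorithm finds an $\eps$-approximate optimal solution to \ref{ro} in
\[
\Oh\Big(\Gamma\cdot\min\big\{T+\sqrt{kb},\ MT\log(2+B/\eps)\big\}\Big)
\]
rounds. The numbers of projections are $\Oh(\Gamma)$ times those in the corresponding part, (i) or (iii), of Theorem~\ref{thm:minmax}.
\end{theorem}

If $b\le\max\{a,k\}$ or $k\le1$, then $\sqrt{kb}\le T$ and the number of rounds is $\Oh(\Gamma T)$ for every $M$. In all regimes, for fixed data satisfying Slater's condition, the first bound gives $\Oh(\eps^{-1})$ oracle calls in total, projections included. The same search also covers nonsmooth problems.

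\begin{theorem}\label{thm:nonsmooth}
Let Assumption~\ref{ass:basic} hold. Suppose that the oracle returns subgradients in $x$ of norm at most $D$ and supergradients in $z_m$ of norm at most $E$. Then an $\eps$-approximate optimal solution can be found with $\Oh\big(\Gamma(1+(DR_x+ER_z)^2/\eps^2)\big)$ rounds and projections onto each set.
\end{theorem}

\section{A Matching Lower Bound}\label{sec:lower}

In this section, projections and all computations are free. The algorithm may be randomized and may know every constant in our assumptions.

\begin{theorem}\label{thm:lower}
There is a universal $c_0>0$ with the following property. Fix positive $L_x,L_{xz},L_z,R_x,R_z$ and $\eps$. Consider the instances of \ref{ro}, of any dimension, that satisfy Assumptions~\ref{ass:basic} and~\ref{ass:smooth} and in which $M=1$, the sets are balls centered at the origin, Slater's condition holds and some multiplier is at most $3$. Suppose that on each of them an algorithm uses at most $Q$ rounds and returns an $\eps$-approximate optimal solution with probability at least $2/3$. Then $Q+1\ge c_0T$.
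\end{theorem}

\begin{corollary}\label{cor:sp}
Over all convex-concave functions with constants $(L_x,L_{xz},L_z)$ on convex sets of radii $R_x$ and $R_z$, the worst-case number of rounds needed to reach duality gap $\eps$ is $\Theta(T)$ once $T$ exceeds a universal constant. This holds for deterministic and for randomized algorithms.
\end{corollary}

The corollary also applies to the strongly convex-strongly concave problem with moduli $\mu_x$ and $\mu_z$. No algorithm can solve all such problems over balls in $\sqrt{L_x/\mu_x}+\sqrt{L_z/\mu_z}+L_{xz}/\sqrt{\mu_x\mu_z}$ rounds, even up to logarithms. Indeed, regularizing with $\mu_x=\eps/(2R_x^2)$ and $\mu_z=\eps/(2R_z^2)$ would then contradict Corollary~\ref{cor:sp} at $a=b=k^2$.

We now describe the instance behind the term $\sqrt k(ab)^{1/4}$. The usual hard instance for the term $k$ is the bilinear chain $\sum_it_i(s_i-s_{i+1})$, in which each round uncovers one link. The usual hard instance for $\sqrt a$ is a quadratic form on a path. To multiply the two difficulties, we insert a path with $p$ edges between consecutive nodes of the bilinear chain, in both variables.

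This alone does not help, because the derivative of $t(s-s')$ in $s'$ uncovers the far node at once. We therefore replace the bilinear link by
\begin{equation}\label{eq:link}
\beta(s,s',t,t')=t(s-s')+\tfrac12[d-s']_+^2-\tfrac12[-d-t']_+^2+[-d]_+^2-\tfrac12[d]_+^2-\tfrac12(s-s')^2,
\end{equation}
where $d=(s-s')-(t-t')$. This link says nothing about the far node $(s',t')$ until that node has been reached along the paths. It fails to be convex-concave only in the differences $s-s'$ and $t-t'$, where the paths supply curvature.

\begin{lemma}\label{lem:link}
The gradient of $\beta$ is $30$-Lipschitz and vanishes at the origin. Moreover:
\begin{enumerate}
\item[(i)] $\partial_{s'}\beta=\partial_{t'}\beta=0$ whenever $s'=t'=0$;
\item[(ii)] $\beta+2(s-s')^2-2(t-t')^2$ is convex in $(s,s')$ and concave in $(t,t')$;
\item[(iii)] $\beta\le(t-t')^2$ if $s=s'\ge0$, and $\beta\ge t(s-s')-(s-s')^2$ if $t=t'\ge0$.
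\end{enumerate}
\end{lemma}

For integers $n,p\ge1$, $J=np$, a number $r_x>0$ and vectors $\xi,\zeta\in\R^{J+1}$ indexed by $0,\dots,J$, define
\begin{equation}\label{eq:H}
\begin{gathered}
H(\xi,\zeta)=\zeta_0(r_x-\xi_0)+\sum_{i=0}^{n-1}\beta\big(\xi_{ip},\xi_{(i+1)p},\zeta_{ip},\zeta_{(i+1)p}\big)+W(\xi)-W(\zeta),\\
W(\xi)=2p\sum_{j=0}^{J-1}(\xi_j-\xi_{j+1})^2 .
\end{gathered}
\end{equation}

We call a convex-concave function $h$ on $\R^{J+1}\times\R^{J+1}$ with Lipschitz gradient a \emph{chain} if, writing $u_j=(x_j,z_j)$, we have for each $j\in[J]$
\[
\nabla_{u_j}h(u)=0\quad\text{whenever}\quad u_{j-1}=u_j=\dots=u_J=0 .
\]
A chain is \emph{admissible} if it satisfies the Lipschitz conditions of Assumption~\ref{ass:smooth} with constants $L_x/2$, $L_{xz}/2$ and $L_z/2$. It is \emph{hard} if it is admissible and
\begin{equation}\label{eq:hard}
\min_{\|x\|\le R_x}\ \max_{\|z\|\le R_z}h(x,z)\le0,\qquad\min_{\|x\|\le R_x,\ x_J=0}\ \max_{\|z\|\le R_z}h(x,z)\ge3\eps .
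\end{equation}

\begin{proposition}\label{prop:hard}
Suppose that $k\ge1100$ and $\sqrt{ab}\ge2k$. Let $n=\lfloor k/1100\rfloor$ and $p=\lfloor(\sqrt{ab}/(2k))^{1/2}\rfloor$. Then a rescaling of $H$ is a hard chain with $J=np=\Omega(\sqrt k(ab)^{1/4})$.
\end{proposition}

Appendix~\ref{app:lower} shows that a hard chain forces at least $J$ rounds. This does not conflict with the splitting methods of \citet{jst}. They require a separate oracle for a convex-concave coupling term, whereas only the sum \eqref{eq:H} can be queried here.

\section{Conclusion}

The number of rounds needed for smooth RO is governed by the quantity $T$ in \eqref{eq:T}, whose last term is absent for bilinear couplings. Our bounds match up to a universal constant for saddle-point problems, and for RO with bounded multipliers and any number of constraints when $b\le\max\{a,k\}$. We have not shown that $\Oh(T)$ rounds suffice for every RO problem. We do not know whether the factor $\Gamma$ is necessary. For $b>\max\{a,k\}$, a further factor of at most $\min\{(b/a)^{1/4},M\log(2+B/\eps)\}$ separates the two bounds.

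\appendix

\section{Outer Convergence Analysis}

We use the following consequence of the Cauchy--Schwarz inequality. For $\alpha>0$, $\alpha'\ge0$ and vectors $e,e'$,
\begin{equation}\label{eq:cs}
\alpha\|e\|^2+\alpha'\|e'\|^2\ge\frac{\alpha\alpha'}{\alpha+\alpha'}\|e+e'\|^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
Part (ii) follows by summing the $n$ inequalities \eqref{eq:step} and using the convexity of $G(\cdot,w)$.

For part (i), let $q_t=\omega_t\theta_t=\omega_t-\omega_{t-1}$. We have $\omega_t\le1$, $q_t\le2/n$ and $\omega_t\theta_t^2\le4/n^2$, which gives the constants of $G^t$. Also $\sum_tq_t=1$ and $\bar x_n=\sum_tq_tu_t$. Put $\gamma'=\gamma/(1+2\gamma)$ and
\[
Q_t(x)=\sum_{i\le t}q_i\E_{\pi_i}G(x,\cdot)+\sigma_t\|x-y\|^2-\sigma_t\|x-y_t\|^2-\gamma'\sigma\sum_{i\le t}q_i\|u_i-y\|^2 .
\]
We claim that for all $x\in\X$ and all scenarios $w$,
\begin{equation}\label{eq:inv}
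\omega_tG(\bar x_t,w)-P_c(w)+P_{c_t}(w)\le Q_t(x).
\end{equation}
Both sides vanish at $t=0$. Assume \eqref{eq:inv} for $t-1$. By convexity, $G^t(x,w')\le Q_{t-1}(x)+q_tG(x,w')$ for every scenario $w'$. The left side of \eqref{eq:inv} equals $G^t(u_t,w)-P_{c_{t-1}}(w)+P_{c_t}(w)$. By \eqref{eq:step} for $G^t$, it is therefore at most
\begin{equation}\label{eq:mid}
Q_{t-1}(x)+q_t\E_{\pi_t}G(x,\cdot)+\sigma_t\|x-\hat y_t\|^2-\sigma_t\|x-y_t\|^2-\gamma\sigma_t\|u_t-\hat y_t\|^2 .
\end{equation}
Let $\Delta_t=\sigma_t-\sigma_{t-1}=\sigma q_t/2$. The definition of $\hat y_t$ gives
\[
\sigma_t\|x-\hat y_t\|^2=\sigma_{t-1}\|x-y_{t-1}\|^2+\Delta_t\|x-y\|^2-\frac{\sigma_t\Delta_t}{\sigma_{t-1}}\|\hat y_t-y\|^2 .
\]
Since $q_t\le\omega_t\le1$, we have $\sigma_t\ge2\Delta_t$. Hence \eqref{eq:cs} yields
\[
\frac{\sigma_t\Delta_t}{\sigma_{t-1}}\|\hat y_t-y\|^2+\gamma\sigma_t\|u_t-\hat y_t\|^2\ge\Delta_t\frac{2\gamma}{1+2\gamma}\|u_t-y\|^2=\gamma'\sigma q_t\|u_t-y\|^2 .
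\]
Thus \eqref{eq:mid} is at most $Q_t(x)$, which proves the claim. At $t=n$ we have $\omega_n=1$, $\sigma_n=\sigma$ and $\sum_iq_i\|u_i-y\|^2\ge\|\bar x_n-y\|^2$. So \eqref{eq:inv} implies \eqref{eq:step} with $\gamma'$.
\end{proof}

\section{Inner Convergence Analysis}

\begin{proof}[Proof of Proposition~\ref{prop:inner}]
(i) We go through the four layers. In (N1), let $S(x)=\tau\log\sum_m\lambda_me^{G_m(x)/\tau}$ and $\ell=\sum_m\pi_mG_m$. Then
\[
G_m(\bar x)=S(\bar x)+\tau\log(\lambda_m^+/\lambda_m),\qquad\nabla S(y)=\nabla\ell,\qquad\ell(y)=S(y)+\tau\sum_m\pi_m\log\frac{\pi_m}{\lambda_m}\ge S(y).
\]
The Hessian of $S$ is $1/\tau$ times a covariance matrix of the vectors $\nabla G_m$, so its norm is at most $D^2/\tau\le\sigma$. Hence $S(\bar x)\le\ell(\bar x)+\frac\sigma2\|\bar x-y\|^2$. The point $\bar x$ minimizes $\ell+\sigma\|\cdot-y\|^2$ over $\X$, so
\[
\ell(\bar x)-\ell(x)\le\sigma\|x-y\|^2-\sigma\|x-\bar x\|^2-\sigma\|\bar x-y\|^2\qquad\forall x\in\X .
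\]
Together these facts show that (N1) returns a $\frac12$-step.

In (N2), the families $G^t$ are affine and $(2D/n)^2\le\sigma\tau/2\le\sigma_t\tau$. By Proposition~\ref{prop:outer}, (N2) returns a $\frac14$-step. It uses $\Oh(1+D/\sqrt{\sigma\tau})$ projections.

In (N3), the linearization $\ell_m$ satisfies $\ell_m\le G_m\le\ell_m+\frac\sigma8\|\cdot-y\|^2$. So (N3) returns a $\frac18$-step and uses one round.

In (N4), $4L_x/n^2\le\sigma/8\le\sigma_t/4$, so (N3) applies and the output is a $\frac1{10}$-step. It uses $n$ rounds and $n\cdot\Oh(1+D/(n\sqrt{\sigma\tau}))$ projections.

(ii) The cost follows from (i). Fix $x\in\X$, an index $m$ and $z\in\Z_m$. Apply (i) to the three stages of Algorithm~\ref{alg:inner}, taking $\hat z_m$ as the comparison point in the first:
\begin{align*}
G_m(y,\hat z_m)-G_m(y,\tilde z_m)&\le\tfrac\rho{20}\|\hat z_m-z_m\|^2-\tfrac\rho{200}\|\tilde z_m-z_m\|^2,\\
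G_m(\bar x,\tilde z_m)-\textstyle\sum_l\pi_lG_l(x,\tilde z_l)&\le\sigma\|x-y\|^2-\sigma\|x-y^+\|^2+\tau\log\tfrac{\lambda_m^+}{\lambda_m}-\tfrac\sigma{10}\|\bar x-y\|^2,\\
G_m(\bar x,z)-G_m(\bar x,\hat z_m)&\le\rho\|z-z_m\|^2-\rho\|z-z_m^+\|^2-\tfrac\rho{10}\|\hat z_m-z_m\|^2 .
\end{align*}
By \eqref{eq:rect},
\[
G_m(\bar x,\hat z_m)-G_m(\bar x,\tilde z_m)\le G_m(y,\hat z_m)-G_m(y,\tilde z_m)+L_{xz}\|\bar x-y\|\,\|\hat z_m-\tilde z_m\| .
\]
Adding the four inequalities gives \eqref{eq:step} with $\gamma=0$, except that the right side has the extra term
\[
L_{xz}\|\bar x-y\|\,\|\hat z_m-\tilde z_m\|-\tfrac\sigma{10}\|\bar x-y\|^2-\tfrac\rho{20}\|\hat z_m-z_m\|^2-\tfrac\rho{200}\|\tilde z_m-z_m\|^2 .
\]
By \eqref{eq:cs}, the last two terms are together at most $-\frac\rho{220}\|\hat z_m-\tilde z_m\|^2$. Since $L_{xz}^2\le\sigma\rho/576\le4\cdot\frac\sigma{10}\cdot\frac\rho{220}$, the extra term is nonpositive.
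\end{proof}

\section{Oracle Complexity}

\begin{proof}[Proof of Theorem~\ref{thm:minmax}]
(i) Start from $y=x^0$ and the state formed by the $z_m^0$ and the uniform $\lambda$. The inner algorithm is called with a weight $\sigma_t\ge\sigma/2$ on families with constants
\[
\Big(\frac{4L_x}{n_1^2n_2},\ \frac{2L_{xz}}{n_1n_2},\ \frac{L_z}{n_2},\ \frac{2D}{n_1n_2}\Big).
\]
By \eqref{eq:par}, $L_{xz}/\sqrt{\sigma\rho}=3k$ and $n_1n_2\ge204k\ge48\sqrt2\cdot3k$. So Proposition~\ref{prop:inner}(ii) applies. By Proposition~\ref{prop:outer}, the output is a $0$-step for $G$, and therefore
\begin{equation}\label{eq:final}
G(\bar x,w)-\E_\pi G(x,\cdot)\le\sigma R_x^2+\rho R_z^2+\tau\log(M+1)\le\eps\qquad\forall x,w .
\end{equation}
This gives $\Phi(\bar x)\le\min\Phi+\eps$. Since $n_1n_2\le2K$, the number of rounds is
\[
n_1n_2\cdot\Oh\Big(1+\sqrt{\frac a{n_1^2n_2}}+\sqrt{\frac b{n_2}}\Big)=\Oh\Big(K+\sqrt{an_2}+K\sqrt{\frac b{n_2}}\Big).
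\]
The choice of $n_2$ gives $\sqrt{an_2}\le\sqrt a+\sqrt K(ab)^{1/4}$ and $K\sqrt{b/n_2}\le\sqrt K\max\{(ab)^{1/4},\sqrt b\}$. As $K\le1+204k$, the total is $\Oh(T+\sqrt{kb})$. The projections obey the same bound, apart from $\Oh(D/\sqrt{\sigma\tau})$ additional projections onto $\X$.

(ii) Let $\bar z$ be the mean of $\pi$. By concavity, $\E_\pi G(x,\cdot)\le G(x,\bar z)$, so \eqref{eq:final} bounds the duality gap. If $b\le a$, then $\sqrt{kb}\le T$. If $b>a$, run the algorithm on $(z,x)\mapsto-G(x,z)$. This exchanges $a$ and $b$, and preserves \eqref{eq:rect}, $T$ and the duality gap.

(iii) Let $F_m(x)=\max_zG_m(x,z)$, $\Phi^\star=\min\Phi$ and $\eta=\eps/4$. Fix a probability vector $\lambda$ with positive entries. In the variables $x$ and $(\sqrt{\lambda_m}z_m)_m$, the single function $\sum_m\lambda_mG_m(x,z_m)$ has constants $(L_x,L_{xz},L_z)$ and radii $R_x$ and $R_z$. By (ii), $\Oh(T)$ rounds give a point $x$ with $\sum_m\lambda_mF_m(x)\le\Phi^\star+\eta$. Ascent steps with weight $\eta/R_z^2$ then give, in $\Oh(1+\sqrt b)$ rounds, a vector $q$ with $F_m(x)-\eta\le q_m\le F_m(x)$ and $|q_m|\le B$.

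Let $\mathcal P_1$ be the probability simplex, which has dimension $M$. At stage $i$, apply this procedure to the centroid $\lambda^i$ of $\mathcal P_i$ to obtain $x^i$ and $q^i$. Note that $\langle\lambda^i,q^i\rangle\le\Phi^\star+\eta$. If the entries of $q^i$ are all equal, then $\Phi(x^i)\le\Phi^\star+2\eta$ and we stop. Otherwise put $\mathcal P_{i+1}=\{\lambda\in\mathcal P_i:\langle\lambda-\lambda^i,q^i\rangle\ge0\}$.

A hyperplane through the centroid of a convex body leaves at least a fraction $1/e$ of the volume on each side \citep{gr}. Let $\vartheta=\eta/(B+\eta)$. After $\Oh(M\log(2+B/\eps))$ stages, the remaining volume is less than $\vartheta^M$ times that of $\mathcal P_1$. So for every $\lambda\in\mathcal P_1$, some point $\lambda'\in(1-\vartheta)\lambda+\vartheta\mathcal P_1$ was removed at some stage $i$. For this $i$,
\[
\langle\lambda,q^i\rangle\le\langle\lambda',q^i\rangle+2\vartheta B\le\langle\lambda^i,q^i\rangle+2\eta\le\Phi^\star+3\eta .
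\]
By linear programming duality, there is a probability vector $\alpha$ with $\sum_i\alpha_iq_m^i\le\Phi^\star+3\eta$ for all $m$. It can be computed without oracle calls. By convexity, $\Phi(\sum_i\alpha_ix^i)\le\Phi^\star+4\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Here $\eta=\eps/8$. We compute $x_s$ by part (i) or (iii) of Theorem~\ref{thm:minmax}, and $\hat v_s$ by ascent steps with weight $\eta/R_z^2$. Comparing $x_s$ with an optimal solution gives
\begin{equation}\label{eq:pen}
s\big(f_0(x_s)-f^\star\big)+v(x_s)\le\eta .
\end{equation}
We have $f^\star-f_0(x_s)\le2B$, and also $f^\star-f_0(x_s)\le\|\lambda^\star\|_1v(x_s)$ if a multiplier exists. So \eqref{eq:pen} gives $v(x_s)\le2\eta$ whenever $16\Lambda s\le1$, and every such $s$ is good. The doubling phase thus ends at some $j=\Oh(\log(2+\Lambda))$, and the whole search tests $\Oh(\Gamma)$ values of $s$.

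If $s=1$ is good, then $v(x_1)\le4\eta$ and $f_0(x_1)\le f^\star+\eta$. Otherwise $\theta\in(0,1)$ in \eqref{eq:mix}. Convexity and \eqref{eq:pen} give
\begin{align*}
f_0(\hat x)-f^\star&\le(1-\theta)\frac\eta s+\theta\,\frac{\eta-\hat v_{2s}}{2s}\le\frac{\eta-3\eta/2}s<0,\\
v(\hat x)&\le(1-\theta)4\eta+\theta(\hat v_{2s}+\eta)\le7\eta<\eps.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonsmooth}]
The analysis of the penalty search does not use smoothness, so it suffices to compute $x_s$ and $\hat v_s$. For $x_s$ we use the online scheme of \citet{hk}. At iteration $t\in[n]$, choose $m_t$ maximizing $G_m(x_t,z_{m,t})$. Take a projected subgradient step in $x$ for $G_{m_t}$, of size $R_x/(2D\sqrt n)$, and a projected supergradient step in each $z_m$ for $G_m$, of size $R_z/(E\sqrt n)$. The standard regret bound gives, for all $m$, $z\in\Z_m$ and $x\in\X$,
\[
\frac1n\sum_tG_m(x_t,z)\le\frac1n\sum_tG_{m_t}(x_t,z_{m_t,t})+\frac{ER_z}{\sqrt n}\le\Phi(x)+\frac{2DR_x+ER_z}{\sqrt n}.
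\]
So the average of the $x_t$ is an $\eta$-minimizer once $n\ge(2DR_x+ER_z)^2/\eta^2$. The same number of supergradient steps at the fixed point $x_s$ gives $\hat v_s$.
\end{proof}

\section{Proofs for the Lower Bound}\label{app:lower}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
The gradient of $\frac12[\langle e,\cdot\rangle]_+^2$ is $\|e\|^2$-Lipschitz. The gradients of the six terms of \eqref{eq:link} therefore have Lipschitz constants $\sqrt2,7,7,8,4,2$, whose sum is less than $30$. All of them vanish at the origin.

(i) At $s'=t'=0$ we have $d=s-t$. Differentiating the terms in order gives
\begin{align*}
\partial_{s'}\beta&=-t-2[d]_+-[-d]_++2[-d]_++[d]_++s=d-[d]_++[-d]_+=0,\\
\partial_{t'}\beta&=0+[d]_++2[-d]_+-2[-d]_+-[d]_++0=0 .
\end{align*}

(ii) Fix $(t,t')$. The first, second and fourth terms are convex in $(s,s')$. Each of the other three depends on $(s,s')$ only through $s-s'$, and becomes convex after adding $\frac12(s-s')^2$. Now fix $(s,s')$. The first, third, fifth and sixth terms are concave in $(t,t')$. The second and fourth depend on $(t,t')$ only through $t-t'$. They become concave after subtracting $\frac12(t-t')^2$ and $(t-t')^2$, respectively.

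(iii) If $s=s'\ge0$, then $|d|=|t-t'|$ and $[d-s']_+\le[d]_+$, so $\beta\le[-d]_+^2\le(t-t')^2$. If $t=t'\ge0$, then $d=s-s'$ and $[-d-t']_+\le[-d]_+$, so $\beta\ge td-\frac12[d]_+^2-\frac12d^2\ge td-d^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
By the Cauchy--Schwarz inequality, the quadratic form
\begin{equation}\label{eq:psd}
W(\xi)-2\sum_{i=0}^{n-1}(\xi_{ip}-\xi_{(i+1)p})^2
\end{equation}
is nonnegative, and hence convex. With Lemma~\ref{lem:link}(ii), this shows that $H$ is convex-concave.

Next, let $j\ge1$ and suppose that $\xi_l=\zeta_l=0$ for all $l\ge j-1$. The derivatives of $W(\xi)-W(\zeta)$ in $(\xi_j,\zeta_j)$ vanish. So do those of a link ending at $j$, by Lemma~\ref{lem:link}(i). A link starting at $j$ is evaluated at the origin, where its gradient is zero. Hence $H$ is a chain.

Lemma~\ref{lem:link}(iii) and the nonnegativity of \eqref{eq:psd} give, for any $r_z>0$ and all $\xi,\zeta$,
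\begin{equation}\label{eq:gap}
H(r_x\mathbf1,\zeta)\le0,\qquad H(\xi,r_z\mathbf1)\ge r_z(r_x-\xi_0)+r_z\sum_{i=0}^{n-1}(\xi_{ip}-\xi_{(i+1)p})=r_z(r_x-\xi_J).
\end{equation}

We now rescale. Let $\mu=(L_x/L_z)^{1/4}$. Let $\nu_j=1$ if $p$ divides $j$, and $\nu_j=\sqrt p$ otherwise. Define
\[
h(x,z)=\frac{L_{xz}}{122}H(\xi,\zeta),\qquad\xi_j=\mu\nu_jx_j,\quad\zeta_j=\frac{\nu_jz_j}\mu,\qquad r_x=\frac{\mu R_x}{\sqrt{3n}},\quad r_z=\frac{R_z}{\mu\sqrt{3n}} .
\]
Links of the same parity have disjoint arguments. So the gradient of $H-W(\xi)+W(\zeta)$ is $61$-Lipschitz, and this function involves only coordinates with $\nu_j=1$. The Hessian of $W$ has norm at most $16p$. Therefore the mixed constant of $h$ is at most $L_{xz}/2$. Its constants in $x$ and in $z$ are at most
\[
\frac{L_{xz}}{122}(61+16p^2)\mu^{\pm2}\le L_{xz}\,p^2\mu^{\pm2}.
\]
Since $p^2\le\sqrt{ab}/(2k)=\sqrt{L_xL_z}/(2L_{xz})$, these are at most $L_x/2$ and $L_z/2$. Thus $h$ is admissible.

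Finally, $\sum_j\nu_j^{-2}\le2n+1\le3n$. So $\xi=r_x\mathbf1$ and $\zeta=r_z\mathbf1$ correspond to points in the balls of radii $R_x$ and $R_z$. Now \eqref{eq:hard} follows from \eqref{eq:gap}, because $L_{xz}r_xr_z/122=k\eps/(366n)\ge3\eps$.
\end{proof}

To handle randomized algorithms, we flatten a chain wherever its later coordinates are tiny, and then rotate it at random. The flattening varies slowly enough that convexity is almost preserved.

\begin{lemma}\label{lem:hide}
Let $h$ be an admissible chain with $J\ge1$, and let $\eta>0$. For all large $N$, let $U,V\in\R^{N\times(J+1)}$ be independent uniformly random matrices with orthonormal columns. There is a convex-concave function $g=g_{U,V}$ on $\R^N\times\R^N$ with the following properties.
\begin{enumerate}
\item[(i)] It satisfies the Lipschitz conditions of Assumption~\ref{ass:smooth}, and $|g(x,z)-h(U^\top x,V^\top z)|\le\eta$ for $\|x\|\le R_x$ and $\|z\|\le R_z$.
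\item[(ii)] Let an algorithm query $g$ at most $J-1$ times in these balls and output $\hat x$ with $\|\hat x\|\le R_x$. Then $|(U^\top\hat x)_J|\le\eta$ with probability at least $0.9$.
\item[(iii)] Let $h'$ be an admissible chain that equals $h$ whenever $u_J=0$, and let $g'$ be built from $h'$ with the same $U$ and $V$. With a common random seed, an algorithm as in (ii) has the same output on $g$ and $g'$ with probability at least $0.9$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $\vartheta,\delta\in(0,1)$ and $j\in[J]$, put
\[
r_j(u)^2=\sum_{l\ge j-1}\|u_l\|^2\chi\big(\|u_l\|/\delta-1\big),\qquad\chi_j(u)=\chi\big(\vartheta\log(r_j(u)/\delta)\big),
\]
with $\chi_j=0$ where $r_j=0$. Let $\chi_0=1$, and define the smooth map $\Psi$ by $\Psi(u)_j=\chi_j(u)u_j$. Below, $C$ denotes constants that do not depend on $\vartheta$, $\delta$ or $N$.

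\emph{The Hessian of $h\circ\Psi$.} Where $r_j<\delta$, the function $\chi_j$ vanishes locally. Where $r_j\ge\delta$, the tail $u_{\ge j-1}=(u_l)_{l\ge j-1}$ satisfies $\|u_{\ge j-1}\|^2\le r_j^2+4\delta^2(J+1)\le Cr_j^2$. There we also have $\|\nabla(r_j^2)\|\le Cr_j$ and $\|\nabla^2(r_j^2)\|\le C$, and hence
\[
\|\nabla\chi_j\|\le C\vartheta/r_j,\qquad\|\nabla^2\chi_j\|\le C\vartheta/r_j^2 .
\]
It follows that the Jacobian of $\Psi$ is within $C\vartheta$ of a diagonal matrix $S$ with entries in $[0,1]$. The second derivative of $\Psi_j$ is zero where $r_j<\delta$, and has norm at most $C\vartheta/r_j$ elsewhere. In the latter region, the chain property and the Lipschitz continuity of $\nabla h$ give
\begin{equation}\label{eq:small}
\|\nabla_{u_j}h(\Psi(u))\|\le C\|u_{\ge j-1}\|\le Cr_j .
\end{equation}
If $h$ is twice continuously differentiable, the chain rule now yields
\[
\|\nabla^2(h\circ\Psi)-S\,\nabla^2h(\Psi)\,S\|\le C_1\vartheta ,
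\]
with $C_1$ independent of $\vartheta$ and $\delta$. Multiplying on both sides by $S$ preserves the signs of the two diagonal blocks and does not increase the norm of any block. So
\[
g(x,z)=h\big(\Psi(U^\top x,V^\top z)\big)+\tfrac12C_1\vartheta\big(\|x\|^2-\|z\|^2\big)
\]
is convex-concave, and its constants exceed those of $h$ by at most $2C_1\vartheta$. For general $h$, apply this argument to mollifications of radius less than $\delta$, and let the radius tend to zero. The mollifications are convex-concave with the same constants, and their gradients are within $C\delta$ of $\nabla h$. So the bound $Cr_j$ in \eqref{eq:small} persists.

If $\chi_j<1$, then $\|u_j\|\le r_j+2\delta\le\delta(e^{1/\vartheta}+2)$. Choosing first $\vartheta$ and then $\delta\le\eta$ small enough gives (i). In (iii) we use the same $C_1$, $\vartheta$ and $\delta$ for both chains.

\emph{The queries.} Suppose that $\|u_l\|<\delta$ for all $l\ge i$. Then, near $u$, we have $\chi_j=0$ for $j>i$, and $\Psi$ is unchanged if the coordinates after $i$ are set to zero. Let $g^{(i)}$ be obtained from $g$ by setting those coordinates to zero inside $\Psi$. It involves only the columns $0,\dots,i$ of $U$ and $V$. It has the same value and gradient as $g$ at any point with $u=(U^\top x,V^\top z)$ as above.

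Assume that exactly $J-1$ queries are made, and regard $(\hat x,0)$ as query number $J$. Consider the modified run in which query $i+1$ is answered with $g^{(i)}$, for $0\le i\le J-2$. In this run, query $i+1$ depends only on the random seed and on the columns $0,\dots,i-1$. Given these, each later column is uniform on the unit sphere of a subspace of dimension at least $N-J$. So the coordinates $l\ge i$ of query $i+1$ satisfy
\[
\E\|u_l\|^2\le\frac{R_x^2+R_z^2}{N-J}.
\]
By Markov's inequality and a union bound, for large $N$ all these coordinates of all queries have norm less than $\delta$ with probability at least $0.9$. On that event the modified run coincides with the true run, by induction on $i$. This proves (ii). The modified run uses $h$ only on the subspace $u_J=0$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We first show that a hard chain with $J\ge1$ forces $Q\ge J$. Take $g$ from Lemma~\ref{lem:hide} with $\eta$ small, and let $f_0=0$ and $g_1=g-\eps$. By \eqref{eq:hard}, this instance has a Slater point, and $0$ is a multiplier. If $Q\le J-1$, then $|(U^\top\hat x)_J|\le\eta$ with probability at least $0.9$. In that case \eqref{eq:hard} and the Lipschitz continuity of $h$ on the balls give $f_1(\hat x)\ge2\eps-C\eta>\eps$. Averaged over $(U,V)$, the success probability is then at most $0.1$, a contradiction. We now treat the terms of $T$ in turn.

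\emph{The term $\sqrt a$.} Let $r=R_x/\sqrt{J+1}$ and
\[
h=\frac{L_x}{16}\Big[(r-x_0)^2+\sum_{j<J}(x_j-x_{j+1})^2\Big].
\]
This admissible chain vanishes at $x=r\mathbf1$. It is at least $L_xR_x^2/(16(J+1)^2)$ when $x_J=0$. So it is hard if $J+1\le\sqrt{a/48}$.

\emph{The term $k$.} With the same $r$, let
\[
h=\frac{L_{xz}}4\Big[z_0(r-x_0)+\sum_{j<J}z_j(x_j-x_{j+1})\Big].
\]
This admissible chain vanishes at $x=r\mathbf1$. It equals $L_{xz}R_xR_z/(4(J+1))$ when $x_J=0$ and $z=R_z\mathbf1/\sqrt{J+1}$. So it is hard if $J+1\le k/12$.

\emph{The term $\sqrt b$.} Let $r=R_z/\sqrt{J+1}$ and $J+2\le\sqrt b/8$. For $\iota\in\{0,1\}$, put
\[
h_\iota=-\frac{L_z}{16}\Big[(r-z_0)^2+\sum_{j<J}(z_j-z_{j+1})^2+\iota z_J^2\Big].
\]
These admissible chains agree when $z_J=0$. Over the ball, $\max h_0=0$ and $\max h_1\le-L_zR_z^2/(16(J+2)^2)\le-4\eps$. Let $g_{(\iota)}$ be the function that Lemma~\ref{lem:hide} builds from $h_\iota$ with $\eta=\eps/4$. Fix a vector $e$ of norm $8\eps/R_x$. Instance $\iota$ has $f_0=-\langle e,x\rangle$ and $g_1=\langle e,x\rangle+g_{(\iota)}$.

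In both instances, the point $-R_xe/\|e\|$ has $f_1\le-7\eps$, and $f_0$ varies by $16\eps$ over $\X$. So a multiplier exists and is at most $16/7$. An $\eps$-approximate optimal solution satisfies $\langle e,x\rangle\le\eps+\eta$ in instance $0$, and $\langle e,x\rangle\ge3\eps-\eta$ in instance $1$. Thus no point solves both. With a common seed, the algorithm succeeds on both with probability at least $1/3$. If $Q\le J-1$, its two outputs agree with probability at least $0.9$, a contradiction.

\emph{The term $\sqrt k(ab)^{1/4}$.} The three cases above give $Q+1=\Omega(1+\sqrt a+\sqrt b+k)$. If $k<1100$ or $\sqrt{ab}<2k$, then $\sqrt k(ab)^{1/4}=\Oh(\sqrt a+\sqrt b+k)$ and we are done. Otherwise Proposition~\ref{prop:hard} gives $Q=\Omega(\sqrt k(ab)^{1/4})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sp}]
The upper bound is Theorem~\ref{thm:minmax}(ii). For the lower bound, let $g$ be built from a hard chain. A pair with duality gap at most $\eps$ satisfies $\max_zg(\hat x,z)\le\eps+\eta$. For small $\eta$, this is impossible if $|(U^\top\hat x)_J|\le\eta$. The hard chains above therefore give the terms $\sqrt a$, $k$ and $\sqrt k(ab)^{1/4}$. The term $\sqrt b$ follows from the term $\sqrt a$ by exchanging the two variables.
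\end{proof}

\end{document}
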